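\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{\bar{\mathfrak p}}
\newcommand{\q}{\mathfrak q}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\begin{abstract}
We prove a nonvanishing theorem for twisted central values of symmetric power $L$-functions in which one twist serves all the symmetric powers together. Let $\varphi$ be a non-CM newform of weight $k$ for $\Gamma_0(N)$ which is ordinary at some odd prime not dividing $N$. If $k\geq 6$, we construct a single newform $g$ of weight $3$ such that $L(1/2,\Sym^n\varphi\times g)\neq0$ for every odd $n$. This applies to Ramanujan's $\Delta$. For every non-CM elliptic curve over $\Q$ we prove the analogous statement with $g$ running through the large weights of one family of CM forms. For the same twists we verify the Bloch--Kato conjecture on orders of vanishing for all Tate twists. We compute the Selmer groups directly, and pass to central values by a theorem of Skinner and Urban.
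\end{abstract}

\title[Nonvanishing for all symmetric powers]{On the simultaneous nonvanishing of twisted central values for all symmetric powers of a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (11F70, 11F80, 11R34)}
\maketitle
\tableofcontents

\section{Introduction and statements of theorems}

Let $\varphi$ be a newform of even weight $k\geq2$ for $\Gamma_0(N)$, without complex multiplication, and let $\pi(\varphi)$ be its unitary cuspidal representation. By Newton and Thorne \cite{NT}, $\Pi_n=\Sym^n\pi(\varphi)$ is a cuspidal representation of $\GL_{n+1}(\A_\Q)$ for every $n$. We construct twists of the $\Pi_n$, independent of $n$, whose central values are all nonzero. See Theorem~\ref{thm:main}. We also determine the Bloch--Kato Selmer groups of these twists; see Theorem~\ref{thm:BK}.

The question comes from Raghuram's work \cite{Ra} on the algebraicity of critical values. There the odd symmetric powers are extracted one at a time from $L(s,\Pi_n\times\Pi_{n-1})$, which requires division by the values of the lower ones. Since no simultaneous nonvanishing theorem was available at $s=1/2$, the argument in even weight is run at $s=3/2$. Much has since been proved about algebraicity. Sun \cite{Sun} established the archimedean hypothesis of \cite{Ra}, and Chen \cite{Ch} proved Deligne's conjecture for all symmetric powers in weight at least $5$. These theorems do not decide whether a central value is zero.

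To state our results we need some notation. Let $p\nmid N$ be an odd prime, and fix an isomorphism $\C\simeq\overline\Q_p$. We assume that $\varphi$ is \emph{ordinary}, that is, its $p$-th Fourier coefficient is a $p$-adic unit. Let $K\subset\C$ be any imaginary quadratic field in which $p$ splits, and let $c$ denote complex conjugation. Fix a unitary Hecke character $\psi$ of $K$, unramified above $p$, with $\psi_\infty(z)=z/|z|$ and $\psi\psi^c=1$. Given a Hecke character $\nu$ of $K$ of finite order and $j\geq1$, let $g_{\nu,j}$ be the CM newform of weight $j+1$ attached to $\nu\psi^j$. Then
$$
L_f(s,\Pi_n\times\pi(g_{\nu,j}))=L_f(s,\Pi_{n,K}\otimes\nu\psi^j),
$$
where $\Pi_{n,K}$ is the base change to $K$, and $L_f$ is the finite part of the $L$-function. Call a pair $(n,j)$ of nonnegative integers \emph{admissible} if
\begin{equation}\label{eqn:adm}
n+j\ \text{is odd},\qquad\text{and}\qquad |j-m(k-1)|\geq2\quad\text{for } m=0,1,\dots,n.
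\end{equation}
The parity condition says that $s=1/2$ is critical.

\begin{thm}\label{thm:main}
There are infinitely many Hecke characters $\nu$ of $K$ of finite order such that
$$
L_f(1/2,\Sym^n\pi(\varphi)\times\pi(g_{\nu,j}))\neq0
$$
for every admissible pair $(n,j)$.
\end{thm}

Nothing is assumed about the Galois representation of $\varphi$ modulo $p$. If $k\geq6$, then $(n,2)$ is admissible for all odd $n$, and $(n,3)$ is admissible for all even $n$. The form $\Delta$ is ordinary at $11$, and a non-CM elliptic curve is ordinary at a set of primes of density one. Hence we have:

\begin{cor}\label{cor:main}
\begin{enumerate}
\item Suppose that $k\geq6$; for example, let $\varphi=\Delta$. There are infinitely many newforms $g$ of weight $3$ such that $L_f(1/2,\Pi_n\times\pi(g))\neq0$ for every odd $n$. There are infinitely many newforms of weight $4$ with the same property for every even $n$.
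\item Let $\varphi$ correspond to any non-CM elliptic curve over $\Q$, and let $K$ be any imaginary quadratic field. There are $\psi$ and $\nu$ such that $L_f(1/2,\Pi_n\times\pi(g_{\nu,j}))\neq0$ for all $n\geq0$ and all $j\geq n+3$ with $n+j$ odd.
\end{enumerate}
\end{cor}

Analytic methods produce a nonvanishing character twist of a given cusp form on $\GL_2$ (Rohrlich \cite{Ro}), and reach $\GL_4$ over $\Q$ (Radziwi\l\l\ and Yang \cite{RY}). In higher degree, the closest results are those of Januszewski \cite{Ja} and of Dimitrov, Januszewski and Raghuram \cite{DJR}. Under ordinarity and weight hypotheses, they show that a $p$-adic $L$-function has finitely many zeros. This gives a common nonvanishing twist for any \emph{finite} set of their $L$-functions, but the exceptional set of characters depends on the $L$-function. For powers of a Hecke character, nonvanishing in infinite families goes back to Greenberg \cite{Gr}. We have not found in the literature a non-CM form with one twist known to be nonvanishing for infinitely many symmetric powers.

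Our second theorem concerns Selmer groups. For $n\geq0$, $j\in\Z$ and $s_0\in\frac{n+j}2+\Z$, let $V(n,j,s_0)$ be the $p$-adic representation of $G_K$ with
\begin{equation}\label{eqn:LV}
L(s,V(n,j,s_0))=L_f(s+s_0,\Pi_{n,K}\otimes\nu\psi^j).
\end{equation}
As $s_0$ varies, these are the Tate twists of one representation. Put
$$
h_i=(2i-n)(k-1)+j\qquad(0\leq i\leq n).
$$

\begin{thm}\label{thm:BK}
The characters $\nu$ of Theorem~\ref{thm:main} can be chosen so that, for every $V=V(n,j,s_0)$,
$$
\dim H^1_f(K,V^*(1))=\#\{\,0\leq i\leq n : 2s_0+|h_i|\leq0\,\}.
$$
Moreover, the Bloch--Kato formula
$$
\operatorname{ord}_{s=0}L(s,V)=\dim H^1_f(K,V^*(1))-\dim H^0(K,V^*(1))
$$
holds whenever $s_0\neq1/2$, and it holds for $s_0=1/2$ whenever $(n,j)$ is admissible.
\end{thm}

The proof has two parts.
\begin{enumerate}
\item A twist of order $p$ leaves a representation unchanged modulo the maximal ideal, but changes its local conditions. Mazur and Rubin \cite{MR2} use this to shrink a given Selmer group; see Kriz and Nordentoft \cite{KN} for an analytic counterpart. We have infinitely many Selmer groups, but all the residual representations factor, up to a fixed character, through one finite group $G$. So we work with the group ring $R$ of $G$. Its cohomology at the two primes above $p$ is $R\oplus R$, and we choose the twist so that the global classes land in the \emph{diagonal} (Proposition~\ref{prop:diagonal}). For $\Sym^n$ the two ordinary local conditions are then the binary forms of degree $n$ divisible by a power of $x$, and those divisible by a power of $y$. These subspaces are transverse in every degree and in every characteristic. One entry of the relevant matrix per auxiliary prime is not governed by Chebotarev's theorem. We neutralize it with three primes at a time, by a variant of the pigeonhole argument of Khare, Larsen and Ramakrishna \cite{KLR}.

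\item We must pass from Selmer groups to $L$-values. The theorem of Skinner and Urban \cite{SU} needs a conjugate self-dual representation, and ours are not. Wan's extension \cite{Wan} needs residual irreducibility, which fails for large $n$. We arrange that $\nu\nu^c$ is the character of a biquadratic field $KK'$. Induction from $KK'$ to the second imaginary quadratic field $K'$ then gives a regular conjugate self-dual representation of $\GL_{2n+2}$, to which \cite{SU} applies. This use of an induced character is in the spirit of Harris's tensor product trick \cite{Ha}.
\end{enumerate}

Finally, we say what is not proved. Our twists are Hecke characters of $K$; we do not obtain a Dirichlet character that works for all $n$. For $k=2$ and $k=4$, condition (\ref{eqn:adm}) forces $j>n(k-1)$, so the weight of $g$ has to grow with $n$. The second condition in (\ref{eqn:adm}) is used only to apply \cite{SU}.

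\section{Notations, conventions, and preliminaries}

\subsection{Galois representations}
We write $G_F$ for the absolute Galois group of a field $F$, and $\varepsilon$ for the $p$-adic cyclotomic character, which has Hodge--Tate weight $1$. Class field theory and $L$-functions are normalized by geometric Frobenius elements, so that $\varepsilon$ corresponds to the ad\`elic norm $\|\ \|$. Hecke characters of finite order are identified with Galois characters.

Let $\Psi$ be the character of $G_K$ attached to the algebraic Hecke character $\psi\|\ \|^{1/2}$. Then $\Psi\Psi^c=\varepsilon$. We label the primes $\p,\pb$ above $p$ so that $\Psi$ agrees with $\varepsilon$ on inertia at $\p$ and is unramified at $\pb$.

Let $\rho$ be the $p$-adic representation of $G_\Q$ attached to $\varphi$, normalized by $\det\rho=\varepsilon^{k-1}$. Let $\cO_0$ be the ring of integers of a finite extension of $\Q_p$ over which $\rho$ and $\Psi$ are defined. Every $\Sym^n\rho$ is absolutely irreducible on every open subgroup \cite{Ri}. Since $\varphi$ is ordinary, each decomposition group at $p$ preserves a line, its \emph{ordinary line}. Inertia acts by $\varepsilon^{k-1}$ on this line and trivially on the quotient \cite{Wi}.

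\begin{lemma}\label{lem:lattice}
There are decomposition groups $G_\p,G_{\pb}\subset G_K$ and a $G_\Q$-stable lattice $T_1=\cO_0x\oplus\cO_0y$ in $\rho$ such that $x$ spans the ordinary line of $G_\p$ and $y$ spans that of $G_{\pb}$.
\end{lemma}

\begin{proof}
Choose $G_\p$ and a vector $x\neq0$ in its ordinary line. Let $T_1$ be the $\cO_0$-span of the $G_\Q$-orbit of $x$; it is a lattice because $\rho$ is irreducible. The reduction of $T_1$ is spanned by the orbit of $\bar x$, so $\bar x$ spans a line which is not $G_\Q$-stable. The complement of $G_K$ generates $G_\Q$, so some $\gamma\notin G_K$ moves this line. Take $y=\gamma x$ and $G_{\pb}=\gamma G_\p\gamma^{-1}$.
\end{proof}

These choices are fixed from now on. Suppose that $\nu$ is unramified above $p$. Let $\cO\supset\cO_0$ be a ring of integers containing its values, with uniformizer $\varpi$. Then $V=V(n,j,s_0)$ has the lattice
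\begin{equation}\label{eqn:T}
T=\Sym^n(T_1\otimes\cO)\otimes\Psi^j\varepsilon^t\nu,\qquad t=s_0-\tfrac12(n(k-1)+j)\in\Z,
\end{equation}
with basis $x^iy^{n-i}$. The group $G_\p$ preserves the filtration by powers of $x$, and $G_{\pb}$ preserves the filtration by powers of $y$. On the graded piece spanned by $x^iy^{n-i}$, inertia at $\p$ acts by $\varepsilon^{s_0+h_i/2}$ and inertia at $\pb$ acts by $\varepsilon^{s_0-h_i/2}$. Put
$$
I_\p=\{i: s_0+h_i/2\geq1\},\qquad I_{\pb}=\{i: s_0-h_i/2\geq1\}.
$$
For $v\mid p$, let $T_v^+$ be the span of the $x^iy^{n-i}$ with $i\in I_v$. It is $G_v$-stable, and it accounts for exactly the positive Hodge--Tate weights of $V$ at $v$. Both submodules are spanned by parts of the same basis, so inside $T/\varpi$ we have
\begin{equation}\label{eqn:transverse}
\dim_{\cO/\varpi}\big(T_\p^+/\varpi\ \cap\ T_{\pb}^+/\varpi\big)=|I_\p\cap I_{\pb}|.
\end{equation}

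\subsection{Galois cohomology}
For a finite set $S$ of finite places of $K$ containing $\p$ and $\pb$, let $G_S$ be the Galois group of the maximal extension unramified outside $S$. It has $p$-cohomological dimension at most $2$. We use local duality, the local and global Euler characteristic formulas, and Poitou--Tate duality. One form of the last is the following \cite[Theorem 2.3.4]{MR1}, in which $M^\vee$ is the Cartier dual of a finite module $M$.

\smallskip
\noindent(PT) \emph{If $\mathcal L\subset\mathcal L'$ are Selmer structures on $M$, the image of $H^1_{\mathcal L'}(K,M)$ in $\bigoplus_v\mathcal L'_v/\mathcal L_v$ is the annihilator of $H^1_{\mathcal L^\perp}(K,M^\vee)$ under the sum of the local pairings.}
\smallskip

If $W$ is a de Rham representation of $G_{\Q_p}$, then $\dim H^1_f(\Q_p,W)$ is $\dim H^0(\Q_p,W)$ plus the number of positive Hodge--Tate weights of $W$ \cite[Corollary 3.8.4]{BK}. If $V$ and $V^*(1)$ have no $G_K$-invariants, global duality \cite[II.2.2]{FPR} gives
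\begin{equation}\label{eqn:GW}
\dim H^1_f(K,V)-\dim H^1_f(K,V^*(1))=|I_\p|+|I_{\pb}|-(n+1).
\end{equation}

\subsection{Two elementary lemmas}

\begin{lemma}\label{lem:functor}
Let $D$ be a finite group and $\F$ a finite field. Let $\mathcal H$ be an exact $\F$-linear functor from finite left $\F[D]$-modules to $\F$-vector spaces, with $\dim\mathcal H(Y)=r\dim Y$ for all $Y$. Then $P=\mathcal H(\F[D])$ is a free right $\F[D]$-module of rank $r$, and $\mathcal H(Y)=P\otimes_{\F[D]}Y$ naturally in $Y$.
\end{lemma}

\begin{proof}
The natural map $P\otimes Y\to\mathcal H(Y)$ is bijective for free $Y$, and hence for all $Y$ by right exactness. So $P$ is flat, and therefore projective. The multiplicities of the indecomposable summands of $P$ are determined by the numbers $\dim(P\otimes Y)$ with $Y$ simple. These numbers are the same as for $\F[D]^r$.
\end{proof}

\begin{lemma}\label{lem:cft}
Let $S'$ be a finite set of primes generating the class group of $K$, with group of $S'$-units $U$, and let $\mathfrak r\notin S'$ be a prime. Suppose given characters $\theta_v$ of $K_v^\times$ of finite order for $v\in S'$, and a character $\theta_{\mathfrak r}$ of $(\cO_K/\mathfrak r)^\times$, whose product is trivial on $U$. Then they extend to a Hecke character unramified outside $S'\cup\{\mathfrak r\}$, whose order is the least common multiple of their orders.
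\end{lemma}

\begin{proof}
The id\`ele class group is $\big(\C^\times\times\prod_{v\in S'}K_v^\times\times\prod_{v\notin S'}\cO_{K_v}^\times\big)/U$.
\end{proof}

\section{Galois cohomology with coefficients in a group ring}\label{sec:groupring}

Let $L_0/K$ be the finite extension cut out by the reductions of $T_1$, $\Psi$ and $\varepsilon$ modulo $p\cO_0$, and put $G=\mathrm{Gal}(L_0/K)$. The field $L_0$ is Galois over $\Q$, because $\Psi^c=\varepsilon\Psi^{-1}$. It contains $\mu_p$, so $|G|$ is even. Let $S_0$ be the set of places dividing $Np$ or the conductor of $\psi$. It is stable under $c$, and $L_0/K$ is unramified outside it.

Choose a prime $\ell\equiv1\pmod{4p}$ which is unramified in $K$ and lies below no place of $S_0$. Put $E=K(\sqrt\ell)$, and let $\eta$ be the quadratic character of $E/K$. Note that $p$ splits completely in $E$.

\subsection{A twist of order prime to $p$}
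Given a character $\xi:G_K\to\overline\F_p^\times$, call a finite place $v$ \emph{silent} if $\xi$ is nontrivial on $G_v\cap G_{L_0}$, where $G_v$ is a decomposition group at $v$.

\begin{lemma}\label{lem:nu0}
There are a finite field $\F\subset\overline\F_p$, of cardinality $q>|G|+1$, and a Hecke character $\nu_0$ of order $q-1$, unramified above $p$, with reduction $\xi:G_K\to\F^\times$, such that:
\begin{enumerate}
\item $\nu_0\nu_0^c=\eta$;
\item the map $G_K\to G\times\F^\times\times\{\pm1\}$ given by the projection, $\xi$ and $\eta$ is surjective;
\item the union $S$ of $S_0$ and the ramified places of $\nu_0$ is stable under $c$, contains the places above $\ell$, and consists of silent places.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a Dirichlet character of order $4$ modulo $\ell$, composed with the norm from $K$. Then $\chi\chi^c=\eta$.

We first find a Hecke character $\theta_1$ of finite order such that $\theta_1/\theta_1^c$ has, at each $v\in S_0$, order prime to $p$ and greater than $4|G|$. At a split pair $v,\bar v$, prescribe an unramified character of large prime order at $v$ and the trivial character at $\bar v$. A nonsplit place $v$ has residue characteristic $l\neq p$, and the group $\{a/\bar a:a\in K_v^\times\}$ has characters of arbitrarily large $l$-power order. Prescribe an extension of one of these to a character of $K_v^\times$ of finite order. Above $\ell$, prescribe the trivial character. Finitely many local characters of finite order are always the components of a global one \cite[Chapter X]{AT}. Replacing it by its prime-to-$p$ part, we may assume that $\theta_1$ has order prime to $p$.

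Put $\nu'=\chi\theta_1/\theta_1^c$. Its order at each $v\in S_0$ exceeds $|G|$, so it is nontrivial on $G_v\cap G_{L_0}$. Choose a power $q>|G|+1$ of $p$ such that the order of $\nu'$ divides $q-1$.

Let $S'$ be a finite $c$-stable set which contains $S_0$ and the ramified places of $\nu'$, and which generates the class group. Let $U$ be the group of $S'$-units. Choose a prime $\mathfrak r\notin S'$, split over $\Q$, which splits completely in $K(\mu_{q-1},U^{1/(q-1)})$. Lemma~\ref{lem:cft} gives a character $\theta_2$ of order $q-1$ which is trivial at $S'$, totally ramified at $\mathfrak r$, and unramified elsewhere. Put $\nu_0=\nu'\theta_2/\theta_2^c$.

Property (1) is clear. Inertia at $\mathfrak r$ maps onto $1\times\F^\times\times1$. Also $E\not\subset L_0$, since $E/K$ is ramified above $\ell$. This proves (2). The character $\nu_0$ is ramified at every place above $\ell$, so (1) shows that $S$ is $c$-stable. The places of $S_0$ are silent by construction. At any other place of $S$, inertia lies in $G_{L_0}$ and $\xi$ is nontrivial on it.
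\end{proof}

Put $R=\F[G]$. For a finite left $R$-module $X$, let $X(\xi)$ be $X$ with the action of $G_K$ twisted by $\xi$. Put $M=R(\xi)$. Right multiplication by $R$ commutes with $G_K$, so the cohomology groups of $M$ are right $R$-modules, and $M\otimes_RX=X(\xi)$. Using the trace of $\F$ and a fixed generator of $\mu_p$, we identify $M^\vee$ with $\Hom_\F(M,\F)$, and write $\langle\ ,\ \rangle$ for the pairing. It is a left $R$-module.

\subsection{Cohomology at silent places}
Let $D_v$ be the image of $G_v$ in $G$. For $v\mid p$ we use the decomposition groups of Lemma~\ref{lem:lattice}.

\begin{lemma}\label{lem:silent}
Let $v$ be silent, and let $Y$ be a finite $\F[D_v]$-module. Then $H^0(K_v,Y(\xi))=H^2(K_v,Y(\xi))=0$. If $v\nmid p$, then $H^1(K_v,Y(\xi))=0$. If $v\mid p$, there are isomorphisms
$$
u_v:H^1(K_v,Y(\xi))\xrightarrow{\ \sim\ }Y,
$$
natural in $Y$.
\end{lemma}

\begin{proof}
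Some $\sigma\in G_v\cap G_{L_0}$ acts on $Y(\xi)$ by the scalar $\xi(\sigma)\neq1$. It acts on the Cartier dual by $\xi(\sigma)^{-1}$. So $H^0$ and $H^2$ vanish, and $H^1$ is an exact functor of $Y$. By the Euler characteristic formula, its dimension is $0$ if $v\nmid p$, and is $\dim Y$ if $K_v=\Q_p$. In the second case apply Lemma~\ref{lem:functor}, and choose a generator of $H^1(K_v,\F[D_v](\xi))$.
\end{proof}

We fix $u_\p$ and $u_{\pb}$, and apply them to global classes after restriction. For $Y=R$ they are right $R$-linear, by naturality.

\subsection{Auxiliary primes}
Let $L$ be the compositum of $L_0$ and the field cut out by $\xi$. An \emph{auxiliary prime} is a prime $\q\notin S$ of $K$ which is split over $\Q$, splits completely in $L$, and is inert in $E$. It is taken together with a decomposition group $G_\q$, an arithmetic Frobenius element $\Fr_\q\in G_\q$, and an inertia element $\tau_\q$ generating the maximal pro-$p$ quotient of inertia.

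The conjugate $\bar\q$ of an auxiliary prime is silent. Indeed, it splits completely in $L_0$, and the value of $\xi$ at its Frobenius is $\xi^c(\Fr_\q)=\eta(\Fr_\q)\xi(\Fr_\q)^{-1}=-1$.

The group $G_\q$ acts trivially on $X(\xi)$ and on $\mu_p$. So a class $z\in H^1(K_\q,X(\xi))$ is a homomorphism, and it is freely determined by $z(\Fr_\q)$ and $z(\tau_\q)$. It is unramified if and only if $z(\tau_\q)=0$. For $z\in H^1(K_\q,M)$ and an unramified $z'\in H^1(K_\q,M^\vee)$, the local pairing is
\begin{equation}\label{eqn:pairing}
(z,z')_\q=\langle z(\tau_\q),z'(\Fr_\q)\rangle,
\end{equation}
up to a constant in $\F_p^\times$. We normalize $\tau_\q$ so that the constant is $1$.

\begin{lemma}\label{lem:cheb}
Let $S'\supset S$ be finite, and put $H=H^1(G_{S'},M)$ and $H'=H^1(G_{S'},M^\vee)$. Let $\alpha:H\to R$ be $R$-linear, and let $\beta:H'\to\F$ be $\F$-linear. There is an auxiliary prime $\q\notin S'$ such that
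$$
z(\Fr_\q)=\alpha(z)\quad(z\in H),\qquad\langle1,z'(\Fr_\q)\rangle=\beta(z')\quad(z'\in H').
$$
\end{lemma}

\begin{proof}
Put $\Gamma=\mathrm{Gal}(L/K)=G\times\F^\times$. Let $\zeta$ generate $\F^\times$. The central element $\sigma_0=(1,\zeta)$ acts on $M$ by $\zeta$ and on $M^\vee$ by $\zeta^{-1}$. Hence $H^1(\Gamma,M)=H^1(\Gamma,M^\vee)=0$, and restriction to $G_L$ is injective on $H$ and on $H'$. Evaluation of cocycles gives a $G_K$-equivariant homomorphism
$$
G_L\longrightarrow\Hom_R(H,M)\oplus\Hom_R(H',M^\vee).
$$
We claim that it is surjective.

Its image $J$ is an $\F_p[\Gamma]$-submodule. The elements $\zeta$ and $\zeta^{-1}$ are not conjugate over $\F_p$, because $q\geq5$ and so $p^a+1<q-1$ whenever $p^a<q$. Using polynomials in $\sigma_0$, we see that $J=J_1\oplus J_2$, where $J_1$ and $J_2$ are $\Gamma$-stable $\F$-subspaces of the two summands.

Taking the coefficient of $1\in G$ identifies $\Hom_R(H,M)$ with the $\F$-dual of $H$. Suppose that $z\in H$ is annihilated by $J_1$ under this duality. Since $J_1$ is $G$-stable, every coefficient of $z(\gamma)$ vanishes for every $\gamma\in G_L$. So $z=0$, and $J_1$ is the whole first summand. Likewise, pairing with $1\in M$ identifies $\Hom_R(H',M^\vee)$ with the $\F$-dual of $H'$. The $G$-translates of $1$ span $M$, so the same argument applies to $J_2$. This proves the claim.

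By Lemma~\ref{lem:nu0}(2), $\eta$ is nontrivial on $G_L$. Since $J$ has odd order, some $\gamma\in G_L$ maps to $(\alpha,\beta)$ and has $\eta(\gamma)=-1$. Take a finite Galois extension of $K$ which contains $LE$ and splits all the classes of $H$ and $H'$. By Chebotarev's theorem, the image of $\gamma$ is a Frobenius element above infinitely many primes of $K$ that are split over $\Q$.
\end{proof}

\begin{lemma}\label{lem:new}
Let $S'$ and $\alpha$ be as in Lemma~\ref{lem:cheb}, and let $b_v\in H^1(K_v,M)$ be given for $v\in S'$. There are an auxiliary prime $\q\notin S'$ and a class $\kappa\in H^1(G_{S'\cup\{\q\}},M)$ such that
$$
\kappa(\tau_\q)=1,\qquad\kappa|_{G_v}=b_v\quad(v\in S'),\qquad z(\Fr_\q)=\alpha(z)\quad(z\in H).
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cheb} with $\beta(z')=-\sum_{v\in S'}(b_v,z')_v$. By (\ref{eqn:pairing}), the family consisting of the $b_v$ and a class at $\q$ with $\tau_\q\mapsto1$ annihilates $H'$. Now apply (PT), with $\mathcal L$ zero at $S'$ and unramified elsewhere, and with $\mathcal L'$ unrestricted at $S'\cup\{\q\}$ and unramified elsewhere.
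\end{proof}

The lemma gives no control over the element $\kappa(\Fr_\q)\in R$.

\begin{lemma}\label{lem:free}
There is a finite set $Q_0$ of auxiliary primes with the following properties.
\begin{enumerate}
\item The map $(u_\p,u_{\pb}):H^1(G_{S\cup Q_0},M)\to R\oplus R$ is surjective.
\item For every finite set $Q\supset Q_0$ of auxiliary primes, $H^1(G_{S\cup Q},M)$ is free of rank $1+|Q|$ over $R$, and
$$H^1(G_{S\cup Q},X(\xi))=H^1(G_{S\cup Q},M)\otimes_RX$$
for every finite $R$-module $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cheb}, we can choose $Q_0$ so that no nonzero element of the finite group $H^1(G_S,M^\vee)$ is locally trivial at all of $Q_0$. Then (1) follows from (PT).

A class in $H^1(G_{S\cup Q},M^\vee)$ which is locally trivial at $Q$ comes from $G_S$, and so is zero. Also $H^0(K,M^\vee)=0$. By Poitou--Tate duality and Lemma~\ref{lem:silent}, the map
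$$
H^2(G_{S\cup Q},X(\xi))\longrightarrow\bigoplus_{\q\in Q}H^2(K_\q,X(\xi))\simeq X^{|Q|}
$$
is therefore bijective for $X=R$. Both sides are right exact in $X$, so it is bijective for all $X$. In particular $H^2(G_{S\cup Q},X(\xi))$ is exact in $X$. As $H^0$ vanishes, $H^1(G_{S\cup Q},X(\xi))$ is exact in $X$ too. Its dimension is $(1+|Q|)\dim X$ by the global Euler characteristic formula. Lemma~\ref{lem:functor} gives (2).
\end{proof}

\subsection{The main proposition}

\begin{prop}\label{prop:diagonal}
There is a finite set $Q$ of auxiliary primes with the following property. Let $X$ be any finite $R$-module, and let $z\in H^1(G_{S\cup Q},X(\xi))$ satisfy $z(\Fr_\q)=0$ for all $\q\in Q$. Then
$$
u_\p(z)=u_{\pb}(z),
$$
and $z=0$ if this element of $X$ is zero.
\end{prop}

\begin{proof}
Write $Q_0=\{\mathfrak l_1,\dots,\mathfrak l_r\}$. By Lemma~\ref{lem:free}, there is $e_0\in H^1(G_{S\cup Q_0},M)$ with $u_\p(e_0)=u_{\pb}(e_0)=1$. The kernel of $u_\p$ is a complement to $e_0R$, and it is free of rank $r$ by the Krull--Schmidt theorem. Let $e_1,\dots,e_r$ be a basis of it. For $s\in R$ put
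$$
A(s)=\begin{pmatrix}s&-s&s\\-s&s&s+1\\s+1&-s-1&s\end{pmatrix}.
$$

\emph{Step 1.} For each $i=1,\dots,r$ we find an element $s_i\in R$, three new auxiliary primes $\q_{i1},\q_{i2},\q_{i3}$, and classes $\kappa_{ib}\in H^1(G_{S\cup\{\q_{ib}\}},M)$, such that:
\begin{enumerate}
\item[(a)] $\kappa_{ib}(\tau_{\q_{ib}})=1$, and $\kappa_{ib}$ is locally trivial at $S$;
\item[(b)] $\kappa_{ib}(\Fr_{\mathfrak l_m})=\delta_{im}$ for $1\leq m\leq r$, and $e_m(\Fr_{\q_{ib}})=\delta_{im}$ for $0\leq m\leq r$;
\item[(c)] $\kappa_{ib}(\Fr_{\q_{i'a}})=0$ for $i\neq i'$;
\item[(d)] $\kappa_{ib}(\Fr_{\q_{ia}})=A(s_i)_{ab}$ for $1\leq a,b\leq3$.
\end{enumerate}

We treat the indices $i$ in turn. For each $i$ we choose a sequence of candidates $(\q,\kappa)$ by Lemma~\ref{lem:new}, taking for $S'$ the union of $S$, $Q_0$ and all earlier candidate primes. We always prescribe $b_v=0$ on $S$, and an unramified $b_v$ on $S'\setminus S$. Thus each class $\kappa$ is ramified outside $S$ only at its own prime, where $\kappa(\tau_\q)=1$. It follows that $e_0,\dots,e_r$ and the earlier candidate classes form an $R$-basis of $H^1(G_{S'},M)$. Therefore we may freely prescribe
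$$
\kappa(\Fr_{\mathfrak l_m}),\qquad e_m(\Fr_\q),\qquad\kappa(\Fr_{\q'}),\qquad\kappa'(\Fr_\q),
$$
for all $m$ and all earlier candidates $(\q',\kappa')$.

Prescribe the first two as in (b). Prescribe the last two to be zero if $(\q',\kappa')$ belongs to a smaller index. Sort the earlier candidates for the current index into lists, in order of appearance, according to the value $s=\kappa'(\Fr_{\q'})\in R$. Suppose that every list has at most two members. If $(\q',\kappa')$ is the $a$-th member of the list for $s$, and this list has $b-1$ members, prescribe
$$
\kappa(\Fr_{\q'})=A(s)_{ab},\qquad\kappa'(\Fr_\q)=A(s)_{ba}.
$$
The lists are disjoint, so these prescriptions do not conflict. The new candidate joins the list for $\kappa(\Fr_\q)$, and it has the required values against the members of that list, whichever list it is. After at most $2|R|+1$ steps, the list for some $s_i$ has three members. Keep these three. They satisfy (d), because the diagonal entries of $A(s_i)$ all equal $s_i$. The discarded primes play no further role, since the classes we keep are unramified at them.

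\emph{Step 2.} Let $Q$ consist of $Q_0$ and the $3r$ primes $\q_{ib}$. The $e_m$ and the $\kappa_{ib}$ form a basis of $H^1(G_{S\cup Q},M)$. By Lemma~\ref{lem:free}(2), we can write
$$
z=\sum_{m=0}^re_m\otimes v_m+\sum_{i,b}\kappa_{ib}\otimes w_{ib},\qquad v_m,\,w_{ib}\in X.
$$
Fix $i\geq1$, and put $s=s_i$ and $d=w_{i1}-w_{i2}$. By (b), (c) and (d), the conditions $z(\Fr_{\q_{ia}})=0$ read
\begin{align*}
v_i+sd+sw_{i3}&=0,\\
v_i-sd+(s+1)w_{i3}&=0,\\
v_i+(s+1)d+sw_{i3}&=0.
\end{align*}
The first and third equations give $d=0$. The first and second then give $w_{i3}=0$, and hence $v_i=0$. By (a), it follows that $u_\p(z)=u_{\pb}(z)=v_0$.

Finally, the condition at $\mathfrak l_i$ now reads $e_0(\Fr_{\mathfrak l_i})v_0+2w_{i1}=0$. If $v_0=0$, then all the $w_{ib}$ vanish, because $p$ is odd. So $z=0$.
\end{proof}

\section{Selmer groups of twisted symmetric powers}\label{sec:selmer}

\subsection{A twist of order $p$}
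Fix $Q$ as in Proposition~\ref{prop:diagonal}.

\begin{lemma}\label{lem:nu1}
There is a Hecke character $\nu_1$ of $K$ such that:
\begin{enumerate}
\item $\nu_1^p=\nu_1\nu_1^c=1$, and $\nu_1$ is trivial at $\p$ and $\pb$;
\item $\nu_1(\Fr_\q)=1$ and $\nu_1(\tau_\q)\neq1$ for every $\q\in Q$;
\item every ramified place of $\nu_1$ outside $Q$ is silent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S'\supset S\cup Q$ be a finite $c$-stable set generating the class group, with unit group $U$. For $\q\in Q$, let $\theta_\q$ be a character of $G_\q$ of order $p$ which is trivial on $\Fr_\q$ and nontrivial on $\tau_\q$. Let $\theta_v=1$ for the other $v\in S'$. These other places include the conjugates of the primes of $Q$, which are silent and hence not in $Q$. The product of the $\theta_v$ is a homomorphism $\vartheta:U\to\mu_p$.

The map $U/U^p\to K(\mu_p)^\times/(K(\mu_p)^\times)^p$ is injective. By Kummer theory, some $\sigma\in G_{K(\mu_p)}$ satisfies $\sigma(u^{1/p})/u^{1/p}=\vartheta(u)^{-1}$ for all $u\in U$. The group $\xi(G_{K(\mu_p)})=\F^\times$ has order prime to $p$, so we may also require that $\xi(\sigma)=\zeta$ generates $\F^\times$. Choose a prime $\mathfrak r\notin S'$, split over $\Q$, which has Frobenius $\sigma$ in $L(U^{1/p})$. The $p$-th power residue symbol gives a character of $(\cO_K/\mathfrak r)^\times$ equal to $\vartheta^{-1}$ on $U$. Let $\theta$ be the Hecke character given by Lemma~\ref{lem:cft}, and put $\nu_1=\theta/\theta^c$.

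Properties (1) and (2) are clear. Outside $Q$ and its conjugate, $\nu_1$ can ramify only at $\mathfrak r$ and $\bar{\mathfrak r}$. The values of $\xi$ at their Frobenius elements are $\zeta$ and $\pm\zeta^{-1}$. The $|G|$-th powers of these elements lie in $G_{L_0}$. Since $|G|$ is even and less than $q-1$, the values of $\xi$ on these powers are $\zeta^{\pm|G|}\neq1$. So both places are silent.
\end{proof}

We now define
\begin{equation}\label{eqn:nu}
\nu=\nu_0\nu_1.
\end{equation}
This character is unramified above $p$, it reduces to $\xi$, and it satisfies $\nu\nu^c=\eta$. In particular, different primes $\ell$ give different characters $\nu$. Its construction involved none of $n$, $j$ and $s_0$.

\subsection{The dimension of the Selmer groups}

\begin{thm}\label{thm:selmer}
Let $\nu$ be as in (\ref{eqn:nu}), and let $V=V(n,j,s_0)$ be arbitrary. Then $H^0(K,V)=H^0(K,V^*(1))=0$, and
$$
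\dim H^1_f(K,V)=|I_\p\cap I_{\pb}|,\qquad\dim H^1_f(K,V^*(1))=n+1-|I_\p\cup I_{\pb}|.
$$
In particular, both Selmer groups vanish if $s_0=1/2$.
\end{thm}

\begin{proof}
Let $T$ be the lattice (\ref{eqn:T}). Then $T/\varpi=X(\xi)$, where $X$ is the reduction of $\Sym^n(T_1\otimes\cO)\otimes\Psi^j\varepsilon^t$. This $X$ is a module over $(\cO/\varpi)[G]$, and hence over $R$. Neither $X(\xi)$ nor its Cartier dual has invariants, which gives the first assertion.

Let $S'$ be the union of $S$, $Q$ and the ramified places of $\nu_1$. Let $B\subset H^1(G_{S'},T)$ be the inverse image of $H^1_f(K,V)$. It is saturated, so $B/\varpi$ injects into $H^1(G_{S'},X(\xi))$. Let $z$ be a cocycle representing an element of $B$, with reduction $\bar z$. We examine $\bar z$ at each place of $S'$.

\emph{Places outside $Q$ and prime to $p$.} These are silent, so $\bar z$ is locally trivial by Lemma~\ref{lem:silent}. Hence $\bar z\in H^1(G_{S\cup Q},X(\xi))$.

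\emph{Places $\q\in Q$.} Here $\tau=\tau_\q$ acts on $T$ by a primitive $p$-th root of unity $\omega$. The element $\Fr=\Fr_\q$ acts trivially on $T/pT$, by the definition of $L_0$ and because $\nu_0(\Fr)=\nu_1(\Fr)=1$. The restriction of $z$ to $G_\q$ factors through the tame quotient, in which $\Fr\,\tau=\tau^{N\q}\,\Fr$. Since $N\q\equiv1\pmod p$, we have
$$z(\tau^{N\q})=(1+\omega+\dots+\omega^{N\q-1})z(\tau)=z(\tau).$$
The cocycle relation therefore gives
$$
(\omega-1)z(\Fr)=(\Fr-1)z(\tau)\in pT.
$$
As $p$ is odd, $p/(\omega-1)\in\varpi\cO$. So $\bar z(\Fr_\q)=0$.

\emph{Places $v\mid p$.} By Lemma~\ref{lem:silent}, the reduction of $T/T_v^+$ has no $G_v$-invariants. Hence $H^1(K_v,T/T_v^+)$ is torsion free. The representation $(T/T_v^+)[1/p]$ has no invariants and no positive Hodge--Tate weights, so its $H^1_f$ is zero. It follows that $z$ has zero image in $H^1(K_v,T/T_v^+)$. By the naturality of $u_v$, we get $u_v(\bar z)\in T_v^+/\varpi$.

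Proposition~\ref{prop:diagonal} now shows that $\bar z\mapsto u_\p(\bar z)=u_{\pb}(\bar z)$ embeds $B/\varpi$ in $T_\p^+/\varpi\cap T_{\pb}^+/\varpi$. By (\ref{eqn:transverse}),
$$
\dim H^1_f(K,V)\leq|I_\p\cap I_{\pb}|.
$$
The two integers $s_0\pm h_i/2$ have sum $2s_0$. If $2s_0\leq1$, then $I_\p\cap I_{\pb}$ is empty, and the inequality is an equality. If $2s_0\geq1$, then $I_\p\cup I_{\pb}=\{0,\dots,n\}$. In that case the right side of (\ref{eqn:GW}) is $|I_\p\cap I_{\pb}|$, and again equality holds. The formula for $V^*(1)$ follows from (\ref{eqn:GW}).
\end{proof}

\section{Twisted symmetric power $L$-functions}

\subsection{A theorem of Skinner and Urban}
We use the following case of \cite[\S4]{SU}.

\begin{thm}[Skinner--Urban]\label{thm:SU}
Let $K'$ be an imaginary quadratic field in which $p$ splits. Let $\pi$ be a cuspidal representation of the quasi-split unitary group $\mathrm U(d,d)$ of $K'/\Q$, with $\pi_p$ unramified and $\pi_\infty$ in the holomorphic discrete series. Suppose that its base change $\Sigma$ to $\GL_{2d}(\A_{K'})$ is cuspidal. Suppose also that the parameter of $\Sigma_\infty$ is a sum of characters $(z/|z|)^h$ with distinct odd exponents $h$, of which $d$ are $\geq3$ and $d$ are $\leq-3$. Let $W$ be the $p$-adic representation of $G_{K'}$ with $L(s,W)=L_f(s+1/2,\Sigma)$, and assume that $W$ is irreducible. If $L_f(1/2,\Sigma)=0$, then $H^1_f(K',W^*(1))\neq0$.
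\end{thm}

Two comments on this citation are needed. First, \cite{SU} assumes the existence of Galois representations, with their expected local properties, for holomorphic cusp forms on unitary groups. These are now provided by \cite{Mok,Shin,CH,Ca1,Ca2}. Second, the irreducibility above is in characteristic zero. The restatement in \cite{Wan} carries that paper's standing hypothesis of residual irreducibility. The argument of \cite{SU} constructs the extension at a point of a rigid analytic family, where the residue field has characteristic zero, and it makes no hypothesis modulo $p$. For root number $-1$, see also Bella\"iche and Chenevier \cite{BC}.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\nu$ be as in (\ref{eqn:nu}), let $(n,j)$ be admissible, and put $\lambda=\nu\psi^j$. Then $\lambda\lambda^c=\eta$. Let $K'\neq K$ be the other imaginary quadratic subfield of $E$. The prime $p$ splits in $K'$.

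The base changes $\Pi_{n,K}$ and $\Pi_{n,E}$ exist by \cite{AC}. They are cuspidal, since $\Sym^n\rho$ is irreducible on open subgroups. Put $\lambda_E=\lambda\circ N_{E/K}$, and form the automorphic induction
$$
\Sigma=\mathrm{AI}_{E/K'}(\Pi_{n,E}\otimes\lambda_E).
$$
This is a representation of $\GL_{2n+2}(\A_{K'})$, unramified above $p$, and
\begin{equation}\label{eqn:factor}
L_f(s,\Sigma)=L_f(s,\Pi_{n,K}\otimes\lambda)\,L_f(s,\Pi_{n,K}\otimes\lambda\eta).
\end{equation}
Its Galois representation, normalized as in Theorem~\ref{thm:SU}, is $W=\mathrm{Ind}_{G_E}^{G_{K'}}V$, where $V=V(n,j,1/2)$.

\begin{lemma}
The representations $\Sigma$ and $W$ satisfy the hypotheses of Theorem~\ref{thm:SU}, with $d=n+1$.
\end{lemma}

\begin{proof}
We have $\lambda_E\lambda_E^c=\eta\circ N_{E/K}=1$, and $\Pi_n$ is self-dual. Hence $\Sigma^c\simeq\Sigma^\vee$.

The two embeddings of $E$ extending $K'\subset\C$ restrict to the two different embeddings of $K$. So the exponents of $\Pi_{n,E}\otimes\lambda_E$ at these embeddings are
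$$
(2i-n)(k-1)+j\qquad\text{and}\qquad(2i-n)(k-1)-j\qquad(0\leq i\leq n).
$$
The two lists differ, because $j\neq0$. Therefore neither $\Pi_{n,E}\otimes\lambda_E$ nor the irreducible representation $V|_{G_E}$ is invariant under $\mathrm{Gal}(E/K')$. So $\Sigma$ is cuspidal and $W$ is irreducible.

The exponents of $\Sigma_\infty$ are the union of the two lists, that is, the numbers $\pm h_i$. They are odd, since $n+j$ and $k-1$ are odd. A coincidence between the lists would give $j=m(k-1)$ with $|m|\leq n$. An exponent $\pm1$ would give $j=m(k-1)\pm1$ with $|m|\leq n$. Both are excluded by (\ref{eqn:adm}), which includes $j\geq2$. By symmetry, $n+1$ of the exponents are $\geq3$ and the others are $\leq-3$.

The parameter of $\Sigma_\infty$ is thus a multiplicity free sum of conjugate-symplectic characters, so $\Sigma$ is conjugate-symplectic. By Mok \cite[\S\S2.4--2.5]{Mok}, it defines a simple generic parameter of $\mathrm U(d,d)$, and every member of its global packet occurs in the discrete spectrum. Choose a member $\pi$ whose archimedean component is the holomorphic discrete series. It is cuspidal, being discrete and tempered at infinity. It is unramified at the split prime $p$, because $\Sigma$ is.
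\end{proof}

It remains to compute the Selmer group of $W^*(1)$. By Shapiro's lemma,
$$
H^1_f(K',W^*(1))=H^1_f(E,V^*(1))=H^1_f(K,V^*(1))\oplus H^1_f(K,V^*(1)\otimes\eta).
$$
For $s_0=1/2$ we have $n(k-1)+j+2t=1$ in (\ref{eqn:T}). Together with $\det\rho=\varepsilon^{k-1}$, $\Psi\Psi^c=\varepsilon$ and $\nu\nu^c=\eta$, this gives
$$
V^*(1)\otimes\eta\simeq\Sym^n\rho\otimes\Psi^{-j}\varepsilon^{j+t}\nu^{-1}\eta\simeq V^c.
$$
So the second summand is isomorphic to $H^1_f(K,V)$. Both summands vanish by Theorem~\ref{thm:selmer}, and Theorem~\ref{thm:SU} gives $L_f(1/2,\Sigma)\neq0$. The two factors in (\ref{eqn:factor}) are entire. Hence $L_f(1/2,\Pi_{n,K}\otimes\nu\psi^j)\neq0$. Varying $\ell$ gives infinitely many such $\nu$. \qed

\subsection{Proof of Theorem~\ref{thm:BK}}
An index $i$ lies outside $I_\p\cup I_{\pb}$ exactly when $2s_0+|h_i|\leq0$. So the first formula is Theorem~\ref{thm:selmer}, which also gives $H^0(K,V^*(1))=0$.

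We compare this with the order of vanishing of (\ref{eqn:LV}). The representation $\Pi_{n,K}\otimes\nu\psi^j$ is unitary and cuspidal, and it is not a power of the norm. Its completed $L$-function is
$$
L_f(s,\Pi_{n,K}\otimes\nu\psi^j)\prod_{i=0}^n\Gamma_\C(s+|h_i|/2),\qquad\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).
$$
This function is entire. By Jacquet and Shalika \cite{JS} and the functional equation, it has no zero with $\mathrm{Re}(s)\geq1$ or $\mathrm{Re}(s)\leq0$. Thus, for $s_0\neq1/2$, the order of vanishing of $L_f$ at $s_0$ is the order of the pole of the product of gamma factors. Each $s_0+|h_i|/2$ is an integer, so this order is the number of $i$ with $2s_0+|h_i|\leq0$. For $s_0=1/2$ and $(n,j)$ admissible, both sides of the Bloch--Kato formula are zero, by Theorems~\ref{thm:main} and~\ref{thm:selmer}. \qed

\subsection{Some remarks}

\subsubsection{Varying the weight of $\varphi$}
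The character $\nu$ can also be made independent of $\varphi$ in a Hida family.

\begin{prop}
Suppose that the residual representation $\bar\rho$ is absolutely irreducible. Let $\mathcal F$ be the set of ordinary non-CM newforms for $\Gamma_0(N)$, of all weights, with residual representation $\bar\rho$. There are infinitely many $\nu$ for which the conclusions of Theorems~\ref{thm:main} and~\ref{thm:BK} hold for every member of $\mathcal F$, admissibility being taken with respect to its own weight.
\end{prop}

\begin{proof}
The number of ordinary newforms of level $N$ and given weight is bounded independently of the weight \cite[\S7.2]{Hi}. So the $p$-adic coefficient fields of the members of $\mathcal F$ have bounded degree, and one ring $\cO_0$ serves for all of them. By Hermite's theorem, their representations modulo $p\cO_0$ cut out finitely many fields. Adjoin all these fields to $L_0$.

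For each member, the reduction of the ordinary line is the span of $(\sigma-1)\bar\rho$, with $\sigma$ in the inertia group. Indeed, an odd power of $\varepsilon$ is nontrivial on inertia modulo $p$. This line depends only on $\bar\rho$, so the same element $\gamma$ and the same decomposition groups work in Lemma~\ref{lem:lattice} for every member. The construction of $\nu$ in Sections~\ref{sec:groupring} and~\ref{sec:selmer} uses $\varphi$ only through $L_0$, $S_0$ and these two decomposition groups.
\end{proof}

\subsubsection{The role of the quartic character}
A self-dual twist may have central zeros forced by root numbers. For example, $\Sym^3\pi(\Delta)$ and all its quadratic twists have root number $-1$. The relation $\nu\nu^c=\eta$ is used twice in our argument. It makes the conjugate of each auxiliary prime silent, so that an anticyclotomic twist imposes a condition at only one prime of each conjugate pair. It also becomes trivial over $E$, which restores the conjugate self-duality required in Theorem~\ref{thm:SU}.

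\end{document}
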